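\documentclass[reqno]{amsart}
\usepackage[left=1in,right=1in,top=1in,bottom=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem*{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
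\newcommand{\eps}{\varepsilon}

\title{Free Entropy Dimension Does Not Detect Free Products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, a separable II$_1$ factor is constructed which has infinite $1$-bounded entropy and, for every $n\geq 2$, a generating $n$-tuple of free entropy dimension $n$, but which is not a free product. This factor has no non-degenerate splitting over an amenable subalgebra, and every continuous path of its automorphisms starting at the identity is inner. The obstruction is an overlap gap for a spin glass on the unitary group. As the obstruction is a first-order property, it also follows that no separable free product is elementarily equivalent to a matrix ultraproduct.
\end{abstract}

\maketitle

\section{Introduction}

Voiculescu developed free entropy in two forms: a microstate version, which measures the matricial approximants of a tuple \cite{V1994,V1996}, and a non-microstate version built from conjugate variables \cite{V1998}. The latter was adapted to completely positive maps by Shlyakhtenko \cite{S2000}, to bi-free probability by Charlesworth and Skoufranis \cite{CS2020}, and to both at once by Katsimpas and Skoufranis \cite{KS2021}. A theme of these works is that entropy is largest when freeness is present. For instance, the extremal problems of \cite{NSS1999,KS2021} are solved by R-diagonal and bi-R-diagonal elements, which are characterized by freeness or bi-freeness with amalgamation. Behind them lies a basic question about the generated von Neumann algebra: does a large amount of free entropy force a free product decomposition?

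The value of the free entropy dimension $\delta_0$ is not an invariant of the algebra, since the free group factors are now known to be isomorphic \cite{OAI-iso} (see also \cite{S2026}). What remains invariant is the dichotomy found by Jung \cite{J2007} and quantified by the $1$-bounded entropy $h$ of Hayes \cite{H2018}. Either $h(M)<\infty$, in which case $M$ is called strongly $1$-bounded and all generating tuples satisfy $\delta_0\leq 1$, or $h(M)=\infty$. A II$_1$ factor is strongly $1$-bounded if it has property $\Gamma$, a Cartan subalgebra, a decomposition as a tensor product of II$_1$ factors, or property (T) \cite{J2007,H2018,HJK}. Thus the standard reasons for being freely indecomposable all force $h<\infty$. In the other direction, the main known examples with $h=\infty$ are free products and amalgamated free products over amenable subalgebras \cite{BDJ2008,HJK}. Brown's tuples of finite free entropy which do not generate free group factors \cite{B2005} are also built inside free products. One might therefore hope that $h(M)=\infty$, or at least the existence of generators of maximal free entropy dimension, implies that $M$ splits.

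Our main result is that this is false. A II$_1$ factor is called \emph{pseudomatricial} if it is elementarily equivalent to an ultraproduct of matrix algebras.

\begin{maintheorem}
There exists a separable II$_1$ factor $M$ with the following properties.
\begin{enumerate}[(i)]
\item $h(M)=\infty$, and for every $n\geq 2$ there is a self-adjoint $n$-tuple $x$ with $W^*(x)=M$ and $\delta_0(x)=n$.
\item $M$ is not a free product $M_1*M_2$ with $M_1,M_2\neq\bC$. Nor is it an amalgamated free product $M_1*_BM_2$ in which $B$ is amenable and each $M_i$ contains a unitary orthogonal to $B$.
\item Every continuous path in $\Aut(M)$ starting at the identity consists of inner automorphisms.
\end{enumerate}
Moreover, (ii) and (iii) hold for every separable pseudomatricial II$_1$ factor.
\end{maintheorem}

To our knowledge this is the first separable II$_1$ factor shown to be neither strongly $1$-bounded nor a free product. Two earlier results are closest. Jekel \cite{Je2023} showed that matrix ultraproducts have infinite $1$-bounded entropy. These are not separable, and the usual ways of seeing that they are indecomposable use saturation, which separable subfactors lack. Peterson \cite{P2026} showed that $L(\bF_2)$ is not pseudomatricial. The last sentence of the theorem extends this to all separable free products, including those with property (T) free factors.

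The idea of the proof is as follows. We find a trace polynomial $H$ on the unitary group $\cU(N)$, with random coefficients, whose high-energy points are $\eps$-dense and yet are never at an intermediate distance from one another. In a factor with such a polynomial, a deformation nearly fixes the finitely many coefficients for a short time. During that time no high-energy point can cross its gap, so by density the deformation is uniformly close to the identity. Free products have deformations for which this fails.

Several ingredients are borrowed. The polynomial $H$ is a unitary version of the pure $p$-spin model, which for large degree resembles Derrida's random energy model \cite{D1981}. Forbidden distances between solutions are known as the overlap gap property; see \cite{G2021}, and \cite{GJK} for large-degree spin glasses. A similar shattering of model spaces underlies the failure of the weak Pinsker property for sofic entropy \cite{Bo2022,ABS}, and our theorem can be read as an analogue for free entropy. The free product deformation is a variant of that in \cite{IPP2008}. Concentration of formulas and quantum expanders were applied to matrix ultraproducts in \cite{Je2023,FJP}. The assertion in (i) that the tuples generate $M$ uses the recent solution of the generator problem \cite{OAI-gen}; nothing else depends on that result.

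The paper is arranged in the following way. Section \ref{sec:prelim} collects the results we quote. Section \ref{sec:glass} constructs the spin glass and proves the gap in matrix algebras. Section \ref{sec:gap} transfers the gap to pseudomatricial factors and shows that their deformations converge uniformly, which gives (iii). Section \ref{sec:free} proves (ii) and Section \ref{sec:max} proves (i). Section \ref{sec:other} records further consequences and the questions we leave open. In particular, we do not obtain generators of finite free entropy.

\section{Preliminaries}\label{sec:prelim}

In this section we fix notation and state the known results that will be used. Every von Neumann algebra carries a faithful normal tracial state $\tau$, embeddings are unital and trace preserving, and separable means having separable predual. We write $\tr$ for the normalized trace on $M_N(\bC)$, $\Tr=N\tr$, and $\|x\|_2=\tau(x^*x)^{1/2}$. On the unitary group $\cU(M)$ we also use the pseudometric
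\[
d(y,y')=\min_{|\zeta|=1}\|y-\zeta y'\|_2=\left(2-2|\tau(y'^*y)|\right)^{1/2}.
\]

\subsection*{Ultraproducts}

For a free ultrafilter $\omega$ on $\bN$, let $M^\omega$ denote the ultrapower of $M$. The II$_1$ factor $\cM=\prod_\omega M_N(\bC)$ is called a \emph{matrix ultraproduct}.

A \emph{formula} is built from functions $\re\tau(P(\cdot))$, with $P$ a $*$-polynomial, by applying continuous functions and taking suprema and infima over norm balls. A \emph{sentence} is a formula with no free variables. Two algebras are \emph{elementarily equivalent} if all sentences take the same values in them. One may also quantify over unitaries, because every contraction $x$ is within $\|1-x^*x\|_2$ of a unitary.

We need three facts from \cite{FHS2014}. The value of a sentence in an ultraproduct is the ultralimit of its values. Every separable subset of $\cM$ lies in a separable elementary subfactor of $\cM$. The closure of an increasing union of elementary subfactors is elementary. In particular, elementary subfactors of $\cM$ are pseudomatricial.

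\begin{theorem}[Popa \cite{Po2014}]\label{thm:popa}
Let $M$ be a II$_1$ factor and let $B\subseteq Q\subseteq M^\omega$ be separable von Neumann subalgebras with $B$ amenable. There is a diffuse von Neumann subalgebra $A\subseteq B'\cap M^\omega$ such that
\[
E_B(x_0a_1x_1\cdots a_nx_n)=0
\]
whenever $n\geq1$, $a_i\in A\ominus\bC$, $x_0,x_n\in Q$, and $x_1,\dots,x_{n-1}\in Q\ominus B$.
\end{theorem}

\subsection*{Covering Numbers and Entropy}

Let $\cX_n(M)$ be the set of $n$-tuples of self-adjoint contractions in $M$. It is complete for $\|x\|_2=(\sum_i\|x_i\|_2^2)^{1/2}$. Given $x\in\cX_n(M)$, $z\in\cX_r(M)$, $l\in\bN$, and $\gamma>0$, let $\Gamma(x:z;l,\gamma,N)$ consist of those $X\in\cX_n(M_N(\bC))$ for which there is $Z\in\cX_r(M_N(\bC))$ such that all moments of $(X,Z)$ of degree at most $l$ are within $\gamma$ of those of $(x,z)$. With $K_\eps$ denoting the least number of $\eps$-balls needed to cover a set, put
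\[
\bK_\eps(x:M)=\inf_{z,l,\gamma}\ \limsup_{N\to\infty}\frac1{N^2}\log K_\eps\big(\Gamma(x:z;l,\gamma,N)\big).
\]
Jung's covering formula \cite{J2003} expresses $\delta_0(x)$ through the same quantity with $z$ omitted and larger norms allowed. Both changes enlarge the microstate space, so
\begin{equation}\label{eq:delta}
\limsup_{\eps\to0}\frac{\bK_\eps(x:M)}{|\log\eps|}\leq\delta_0(x)\leq n.
\end{equation}
The $1$-bounded entropy $h(M)$ is the supremum, over all $x$ and $\eps$, of the analogous quantity in which one covers up to simultaneous unitary conjugation \cite[Appendix A]{H2018}. By Theorem \ref{thm:szarek} below, a unitary orbit is covered by $(C_n/\eps)^{N^2}$ balls of radius $\eps$. Hence, for $0<\eps<1$,
\begin{equation}\label{eq:h}
h(M)\geq \bK_{2\eps}(x:M)-\log(C_n/\eps),
\end{equation}
where $C_n$ depends only on $n$.

\subsection*{Random Matrices and Gaussian Processes}

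Let $B(y,\delta)$ be the closed $\|\cdot\|_2$-ball in $\cU(N)$ and let $\mu$ be the Haar probability measure.

\begin{theorem}[Szarek \cite{Sz1982,Sz1998}]\label{thm:szarek}
There is a universal constant $C_0\geq1$ such that for all $N$ and $0<\delta\leq2$,
\[
(\delta/C_0)^{N^2}\leq\mu(B(y,\delta))\leq(C_0\delta)^{N^2}.
\]
Consequently $\cU(N)$ has a $\delta$-net with at most $(2C_0/\delta)^{N^2}$ elements.
\end{theorem}

\begin{theorem}[Hastings \cite{Ha2007}, Pisier \cite{Pi2014}]\label{thm:expander}
For every $\lambda>0$ there is $D\in\bN$ such that for all large $N$ there are $a_1,\dots,a_D\in\cU(N)$ for which the map $\Phi(X)=\frac1D\sum_ja_j^*Xa_j$ satisfies
\[
\|\Phi(X)-\tr(X)\|_2\leq\lambda\|X-\tr(X)\|_2\qquad\text{for all }X\in M_N(\bC).
\]
\end{theorem}

Finally, let $Z$ and $Z'$ be centred Gaussian processes with continuous paths on a compact set. We use the following standard facts \cite{AT2007,L2001}.
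\begin{enumerate}
\item[(G1)] (Sudakov--Fernique) If $\bE(Z_s-Z_t)^2\leq\bE(Z'_s-Z'_t)^2$ for all $s,t$, then $\bE\sup Z\leq\bE\sup Z'$.
\item[(G2)] If $\bE Z_t^2\leq\sigma^2$ for all $t$, then for $u>0$ each of the events $\pm(\sup Z-\bE\sup Z)\geq u$ has probability at most $e^{-u^2/2\sigma^2}$. The same bound holds for a $\sigma$-Lipschitz function of a standard Gaussian vector in place of $\sup Z$.
\item[(G3)] The expected maximum of $L$ independent standard Gaussians is $(1+o(1))\sqrt{2\log L}$ as $L\to\infty$.
\end{enumerate}

\section{A Spin Glass on the Unitary Group}\label{sec:glass}

In this section we prove the finite-dimensional statement on which the rest of the paper depends. For a $*$-polynomial $P(y,b)$ in one variable $y$ and a tuple of variables $b$, write
\[
H_b(y)=\re\tau(P(y,b)).
\]

\begin{theorem}\label{thm:glass}
For every $0<\eps<1$ there are $0<\rho\leq\eps/2$ and a $*$-polynomial $P$ with the following property. For all large $N$ there is a tuple $b$ in $M_N(\bC)$, with entries of norm at most $3$, such that:
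\begin{enumerate}[(i)]
\item for every $c\in\cU(N)$ there is $y\in\cU(N)$ with $\|y-c\|_2\leq\eps$ and $H_b(y)\geq 0.9$;
\item there are no $y,y'\in\cU(N)$ with $H_b(y)\geq0.8$, $H_b(y')\geq0.8$, and $\rho\leq d(y,y')\leq2\rho$.
\end{enumerate}
\end{theorem}

It is essential that $P$ and $\rho$ do not depend on $N$. To define them, let $k\geq 64$ be an even integer, to be chosen large in terms of $\eps$, and put
\[
\rho=\frac4{\sqrt k},\qquad\lambda=\frac1{100k^2}.
\]
Let $a_1,\dots,a_D$ and $\Phi$ be given by Theorem \ref{thm:expander}. For $y\in\cU(N)$, set $y_i=y$ when $i$ is odd and $y_i=y^*$ when $i$ is even. For each of the $m=D^{k-1}$ multi-indices $J=(j_1,\dots,j_{k-1})$ define
\[
w_J(y)=y_1a_{j_1}y_2a_{j_2}\cdots a_{j_{k-1}}y_k.
\]
Since $k$ is even, $w_J(\zeta y)=w_J(y)$ whenever $|\zeta|=1$.

Let $G_J$ be independent $N\times N$ matrices whose entries are independent centred circularly symmetric complex Gaussians of variance $1/N$, and set
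\[
Z(y)=\sqrt{\frac2m}\sum_J\re\Tr\big(G_J^*w_J(y)\big).
\]
For one such matrix $G$ we have $\bE[\re\Tr(G^*X)\re\Tr(G^*Y)]=\frac12\re\tr(Y^*X)$. Hence $Z$ is a centred Gaussian process of variance one, and
\[
\bE[Z(y)Z(y')]=\re K(y,y'),\qquad\text{where}\quad K(y,y')=\frac1m\sum_J\tr\big(w_J(y')^*w_J(y)\big).
\]
The expander makes this covariance nearly a function of $d(y,y')$, uniformly over all pairs.

\begin{lemma}\label{lem:cov}
For all $y,y'\in\cU(N)$, writing $d=d(y,y')$,
\[
\left|K(y,y')-\left(1-\tfrac{d^2}2\right)^k\right|\leq\frac{d^2}{200}.
\]
Consequently:
\begin{enumerate}[(i)]
\item $\bE(Z(y)-Z(y'))^2\leq2k\|y-y'\|_2^2$;
\item if $d(y,y')\geq\rho$, then $\bE[Z(y)Z(y')]\leq0.02$.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiplying $y'$ by a scalar, we may assume that $z=\tr(y'^*y)\geq0$. Then $z=1-d^2/2$, and for every $i$ we have $\tr(y_i'^*y_i)=z$ and $\|y_i-y_i'\|_2=d$. Define
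\[
X_1=y_1'^*y_1,\qquad X_{i+1}=y_{i+1}'^*\,\Phi(X_i)\,y_{i+1},
\]
so that $K(y,y')=\tr(X_k)$. The map $\Phi$ is unital and contracts $\|\cdot\|_2$, so induction gives $\|X_i-1\|_2\leq id$. Therefore $\|X_i-\tr(X_i)\|_2\leq id$. As $\Phi$ preserves the trace,
\[
\tr(X_{i+1})=z\tr(X_i)+\tr\Big(\big(\Phi(X_i)-\tr(X_i)\big)\big(y_{i+1}y_{i+1}'^*-1\big)\Big).
\]
The last term has modulus at most $\lambda id^2$. Summing over $i$ and using $0\leq z\leq1$ yields
\[
|\tr(X_k)-z^k|\leq\lambda k^2d^2/2=d^2/200.
\]

For (i), note that $2-2\re K(y,y')\leq kd^2+d^2/100\leq2kd^2$. For (ii), since $d^2\leq2$, we have $\re K(y,y')\leq e^{-k\rho^2/2}+0.01=e^{-8}+0.01\leq0.02$.
\end{proof}

The next two lemmas compare two energy levels. Up to scale $\rho$, a ball of radius $\eps/2$ contains about $k^{N^2/2}$ nearly independent values of $Z$, so its maximum is about $N\sqrt{\log k}$. The number of pairs at distance comparable to $\rho$ is also only about $k^{N^2/2}$. As the two values in such a pair are nearly independent, they cannot both be much larger than $N\sqrt{(\log k)/2}$.

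\begin{lemma}\label{lem:dense}
If $k$ is large enough in terms of $\eps$, then with probability tending to one as $N\to\infty$, every $c\in\cU(N)$ is within $\eps$ of some $y\in\cU(N)$ with $Z(y)\geq0.9N\sqrt{\log k}$.
\end{lemma}

\begin{proof}
Fix $c\in\cU(N)$. Let $Y$ be a maximal subset of $B(c,\eps/2)$ whose points are at pairwise $d$-distance at least $\rho$. The $d$-balls of radius $\rho$ about the points of $Y$ cover $B(c,\eps/2)$. By choosing a $\rho$-net of phases, each of these $d$-balls is covered by at most $8/\rho$ balls of $\|\cdot\|_2$-radius $2\rho$. Thus Theorem \ref{thm:szarek} gives
\[
|Y|\geq\frac{(\eps/2C_0)^{N^2}}{(8/\rho)(2C_0\rho)^{N^2}}=\frac\rho8\left(\frac{\eps\sqrt k}{16C_0^2}\right)^{N^2}.
\]
If $k$ is large in terms of $\eps$, then $\log|Y|\geq0.49N^2\log k$ for all large $N$.

By Lemma \ref{lem:cov}(ii), distinct $y,y'\in Y$ satisfy $\bE(Z(y)-Z(y'))^2\geq1.96$. Comparing with independent Gaussians of variance $0.98$ by (G1), and using (G3), we obtain for large $N$ that
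\[
\bE\max_YZ\geq(1-o(1))\sqrt{0.98}\sqrt{0.98N^2\log k}\geq0.95N\sqrt{\log k}.
\]
By (G2), the probability that $\max_YZ<0.9N\sqrt{\log k}$ is at most $k^{-N^2/800}$.

Now let $c$ range over an $\eps/2$-net of size at most $(4C_0/\eps)^{N^2}$. When $k^{1/800}>4C_0/\eps$, the union bound completes the proof.
\end{proof}

\begin{lemma}\label{lem:pairs}
If $k$ is large enough, then with probability tending to one as $N\to\infty$, all $y,y'\in\cU(N)$ with $\rho\leq d(y,y')\leq2\rho$ satisfy $Z(y)+Z(y')<1.6N\sqrt{\log k}$.
\end{lemma}

\begin{proof}
Put $\delta=1/\sqrt k$, so that $2\rho=8\delta$. Let $\Lambda$ be a $\delta$-net of $\cU(N)$ with $|\Lambda|\leq(2C_0\sqrt k)^{N^2}$. For $c\in\Lambda$ define
\[
W_c=\sup\{Z(y)+Z(y')\,\mid\,y,y'\in B(c,9\delta),\ d(y,y')\geq\rho\}.
\]
Multiplying $y'$ by a phase changes neither $Z(y')$ nor $d(y,y')$. After doing so, every pair in the statement occurs in one of these suprema.

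By Lemma \ref{lem:cov}(i), the increments of $Z$ are dominated by those of the linear process $Z'(y)=2\sqrt k\re\Tr(G^*y)$. Since $\bE Z'(c)=0$ and $\bE\|G\|_2\leq1$, (G1) gives
\[
\bE\sup_{B(c,9\delta)}Z\leq\bE\sup_{y\in B(c,9\delta)}\big(Z'(y)-Z'(c)\big)\leq2\sqrt k\cdot N\cdot9\delta=18N.
\]
Hence $\bE W_c\leq36N$. By Lemma \ref{lem:cov}(ii), each variable $Z(y)+Z(y')$ in the definition of $W_c$ has variance at most $2.04$. Therefore (G2) gives
\[
\bP\left(W_c\geq36N+1.5N\sqrt{\log k}\right)\leq\exp\left(-\frac{2.25}{4.08}N^2\log k\right)\leq k^{-0.55N^2}.
\]
If $k^{0.05}>2C_0$, the sum of these probabilities over $c\in\Lambda$ tends to zero. If also $36\leq0.1\sqrt{\log k}$, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:glass}]
Choose $k$ so that both lemmas apply and $\rho\leq\eps/2$. Let $b$ consist of the matrices $a_j$ and $G_J$, and let
\[
P(y,b)=\sqrt{\frac2{m\log k}}\sum_JG_J^*w_J(y).
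\]
As a formal $*$-polynomial, $P$ is independent of $N$, and $H_b=Z/(N\sqrt{\log k})$. Each $\|G_J\|$ tends to $2$ in probability. So for large $N$ there is an outcome for which all $\|G_J\|\leq3$ and the conclusions of Lemmas \ref{lem:dense} and \ref{lem:pairs} hold.
\end{proof}

\section{Overlap Gaps and Deformations}\label{sec:gap}

In this section we formulate the conclusion of Theorem \ref{thm:glass} for II$_1$ factors and show that it is a rigidity property.

\begin{definition}\label{defn:gap}
A II$_1$ factor $M$ has an \emph{overlap gap at scale $\eps$} if there are a $*$-polynomial $P$, a tuple $b$ in $M$, and real numbers $e_0<e_1$ and $0<\rho_0<\rho_1\leq\eps$ such that:
\begin{enumerate}[(i)]
\item for every $c\in\cU(M)$ there is $y\in\cU(M)$ with $\|y-c\|_2\leq\eps$ and $H_b(y)\geq e_1$;
\item there are no $y,y'\in\cU(M)$ with $H_b(y)>e_0$, $H_b(y')>e_0$, and $\rho_0<d(y,y')<\rho_1$.
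\end{enumerate}
\end{definition}

\begin{remark}\label{rem:ultra}
Condition (ii) then holds in $M^\omega$ with the same $b$. Indeed, unitaries of $M^\omega$ lift to sequences of unitaries of $M$, and the inequalities in (ii) are strict.
\end{remark}

\begin{proposition}\label{prop:sentence}
For every $0<\eps<1$ there are a sentence $\sigma$ and $\kappa>0$ such that $\sigma\leq0$ in $M_N(\bC)$ for all large $N$, and every II$_1$ factor in which $\sigma<\kappa$ has an overlap gap at scale $2\eps$. In particular, pseudomatricial factors have an overlap gap at every scale.
\end{proposition}

\begin{proof}
Take $P$ and $\rho$ from Theorem \ref{thm:glass}. With $c,y,y'$ ranging over unitaries, let
\begin{align*}
\varphi(b)&=\sup_c\inf_y\max\big\{\|y-c\|_2-\eps,\ 0.9-H_b(y)\big\},\\
\psi(b)&=\sup_{y,y'}\min\big\{H_b(y)-0.8,\ H_b(y')-0.8,\ d(y,y')-\rho,\ 2\rho-d(y,y')\big\}.
\end{align*}
Let $\sigma=\inf_b\max\{\varphi(b),\psi(b)\}$, the infimum being over tuples with entries of norm at most $3$. Theorem \ref{thm:glass} shows that $\sigma\leq0$ in $M_N(\bC)$ for large $N$. Hence $\sigma\leq0$ in every pseudomatricial factor.

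Put $\kappa=\min\{1/30,\rho/3\}$. If $\sigma<\kappa$ in $M$, choose $b$ in $M$ with $\varphi(b)<\kappa$ and $\psi(b)<\kappa$. Then Definition \ref{defn:gap} holds at scale $2\eps$ with
\[
e_0=0.8+\kappa,\qquad e_1=0.9-\kappa,\qquad\rho_0=\rho+\kappa,\qquad\rho_1=2\rho-\kappa.\qedhere
\]
\end{proof}

\begin{definition}
A \emph{deformation} of $M$ is a family of embeddings $\alpha_t:M\to M^\omega$, for $0\leq t\leq1$, such that $\alpha_0$ is the inclusion and $t\mapsto\alpha_t(x)$ is $\|\cdot\|_2$-continuous for each $x\in M$.
\end{definition}

\begin{theorem}\label{thm:rigid}
Suppose that $M$ has an overlap gap at scale $\eps$ and that $(\alpha_t)$ is a deformation of $M$. Then there is $t_0>0$ such that
\[
\|\alpha_t(x)-x\|_2\leq36\eps\qquad\text{for all }t\leq t_0\text{ and all contractions }x\in M.
\]
In particular, every deformation of a pseudomatricial factor converges to the inclusion uniformly on the unit ball as $t\to0$.
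\end{theorem}

\begin{proof}
Use the notation of Definition \ref{defn:gap}. There is a constant $C$, depending only on $P$ and the norms of the $b_i$, such that
\[
|H_{\alpha_t(b)}(u)-H_b(u)|\leq C\max_i\|\alpha_t(b_i)-b_i\|_2\qquad\text{for all }u\in\cU(M^\omega).
\]
Choose $t_0>0$ so that the right-hand side is less than $e_1-e_0$ for all $t\leq t_0$.

Let $y\in\cU(M)$ satisfy $H_b(y)\geq e_1$. As $\alpha_t$ is a trace-preserving $*$-homomorphism, $H_{\alpha_t(b)}(\alpha_t(y))=H_b(y)$. Hence $H_b(\alpha_t(y))>e_0$ for all $t\leq t_0$. By Remark \ref{rem:ultra}, the continuous function $t\mapsto d(\alpha_t(y),y)$ omits the interval $(\rho_0,\rho_1)$ on $[0,t_0]$. It vanishes at $t=0$, so it is at most $\rho_0$ throughout.

The time $t_0$ does not depend on $y$. Thus Definition \ref{defn:gap}(i) implies that
\[
d(\alpha_t(c),c)\leq2\eps+\rho_0\leq3\eps\qquad\text{for all }c\in\cU(M)\text{ and }t\leq t_0.
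\]

It remains to remove the phase. Let $x=x^*\in M$ with $\|x\|\leq\frac12$, and let $c=(1-x^2)^{1/2}+ix$. Then $c$ is a unitary with $|\tau(c)|\geq\frac12$. Choose $|\zeta|=1$ with $\|\alpha_t(c)-\zeta c\|_2\leq3\eps$. Taking traces gives $|1-\zeta|\leq6\eps$, so $\|\alpha_t(c)-c\|_2\leq9\eps$. Taking imaginary parts gives $\|\alpha_t(x)-x\|_2\leq9\eps$. Every contraction has the form $2x_1+2ix_2$ for two such elements, and the estimate follows.
\end{proof}

\begin{corollary}\label{cor:inner}
Let $M$ be a pseudomatricial II$_1$ factor and let $(\theta_t)_{0\leq t\leq1}$ be a pointwise $\|\cdot\|_2$-continuous path in $\Aut(M)$ with $\theta_0=\mathrm{id}$. Then every $\theta_t$ is inner.
\end{corollary}

\begin{proof}
Suppose first that $\theta\in\Aut(M)$ satisfies $\|\theta(u)-u\|_2\leq\frac12$ for all $u\in\cU(M)$. Let $v$ be the element of least $\|\cdot\|_2$-norm in the closed convex hull of $\{\theta(u)u^*\mid u\in\cU(M)\}$. Then $\|v-1\|_2\leq\frac12$, and uniqueness of $v$ gives $\theta(u)v=vu$ for all $u$. Thus $v^*v$ is central, $v$ is a non-zero multiple of a unitary, and $\theta$ is inner.

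Now fix $s$ and apply Theorem \ref{thm:rigid} to the paths $t\mapsto\theta_s^{-1}\theta_{s\pm t}$. It shows that $\theta_s^{-1}\theta_{s'}$ is inner for all $s'$ near $s$. So the outer class of $\theta_s$ is locally constant in $s$, and hence trivial.
\end{proof}

\section{Free Indecomposability}\label{sec:free}

In this section we prove part (ii) of the main theorem. We realize the free product deformation inside the ultrapower and check that it does not converge uniformly.

\begin{proposition}\label{prop:deform}
Let $M=M_1*_BM_2$ be a separable II$_1$ factor with $B$ amenable. Assume one of the following:
\begin{enumerate}[(a)]
\item there are unitaries $u_i\in M_i$ with $E_B(u_i)=0$ for $i=1,2$;
\item $B=\bC$ and $M_1,M_2\neq\bC$.
\end{enumerate}
Then there are a deformation $(\alpha_t)$ of $M$ and $c>0$ such that
\[
\sup_{\|x\|\leq1}\|\alpha_t(x)-x\|_2\geq c\qquad\text{for all }0<t\leq1.
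\]
In case (a) one may take $c=1$.
\end{proposition}

\begin{proof}
Apply Theorem \ref{thm:popa} with $Q=M$. Choose a self-adjoint unitary $s\in A$ of trace zero, and put $v_t=\cos t+i(\sin t)s$. Note that $v_t$ commutes with $B$.

Let $x=x_1\cdots x_l$ be a reduced word, so that its letters belong alternately to $M_1\ominus B$ and $M_2\ominus B$, and suppose that $n$ of the letters come from $M_2$. Let $x^{(t)}$ be obtained by replacing each letter $x_j$ from $M_2$ by $v_tx_jv_t^*$. Expand all occurrences of $v_t$ and $v_t^*$. One resulting term is $(\cos t)^{2n}x$. Every other term contains $s$, and any two consecutive occurrences of $s$ are separated by a non-empty reduced word, which lies in $M\ominus B$. By Theorem \ref{thm:popa}, these other terms are orthogonal to $M$. Hence
\begin{equation}\label{eq:multiplier}
E_M(x^{(t)})=(\cos t)^{2n}x.
\end{equation}
In particular $E_B(x^{(t)})=0$, so $M_1$ and $v_tM_2v_t^*$ are free with amalgamation over $B$. Therefore there is an embedding $\alpha_t:M\to M^\omega$ which is the identity on $M_1$ and is conjugation by $v_t$ on $M_2$. The path $t\mapsto\alpha_t(x)$ is continuous for words, and hence for all $x\in M$. So $(\alpha_t)$ is a deformation.

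Since $\|\alpha_t(x)-x\|_2\geq\|x\|_2-\|E_M(\alpha_t(x))\|_2$, it suffices to find contractions $z_j\in M$ with $\|z_j\|_2=c$ such that $\|E_M(\alpha_t(z_j))\|_2\to0$ for each $0<t\leq1$.

In case (a), take $z_j=(u_1u_2)^j$ and apply \eqref{eq:multiplier}.

In case (b), choose non-trivial projections $p\in M_1$ and $q\in M_2$. The distribution of $pqp$ has a non-zero absolutely continuous part \cite{VDN1992}. So $W^*(p,q)$ contains a weakly null sequence of contractions $z_j$ of constant norm $\|z_j\|_2=c>0$. The alternating words in $p-\tau(p)$ and $q-\tau(q)$, together with $1$, form an orthogonal basis of $L^2(W^*(p,q))$. For each $n$, only finitely many of them have $n$ letters from $M_2$. By \eqref{eq:multiplier}, $E_M\circ\alpha_t$ is compact on this space when $0<t\leq1$, so $\|E_M(\alpha_t(z_j))\|_2\to0$.
\end{proof}

Combining Proposition \ref{prop:deform} with Theorem \ref{thm:rigid} gives the following.

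\begin{theorem}\label{thm:indec}
A separable pseudomatricial II$_1$ factor has no decomposition as in Proposition \ref{prop:deform}. In particular, it is not a free product of two algebras different from $\bC$.
\end{theorem}

\section{Maximizing Free Entropy Dimension}\label{sec:max}

In this section we construct a separable pseudomatricial factor whose generic tuples generate it and have maximal free entropy dimension. Fix a matrix ultraproduct $\cM=\prod_\omega M_N(\bC)$.

\begin{theorem}\label{thm:max}
There is a separable elementary subfactor $M\subseteq\cM$ with $h(M)=\infty$ and with the following property. Let $n\geq2$ and let $f:(0,1)\to\bR$ satisfy $f(\eps)\to\infty$ as $\eps\to0$. Then a comeagre set of $x\in\cX_n(M)$ satisfy $W^*(x)=M$ and
\begin{equation}\label{eq:deficit}
\bK_\eps(x:M)\geq n|\log\eps|-f(\eps)\qquad\text{for arbitrarily small }\eps>0.
\end{equation}
\end{theorem}

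We need three lemmas. The first uses concentration of formulas, as in \cite{Je2023,FJP}. It shows that a typical Gaussian perturbation keeps its entropy in the presence of everything else in $\cM$.

\begin{lemma}\label{lem:generic}
Let $x\in\cX_n(\cM)$ and $0<t<1$. There is $x'\in\cX_n(\cM)$ with $\|x_i'-x_i\|\leq2t$ for all $i$, and
\[
\bK_\eps(x':\cM)\geq n\log\frac t{5\eps}\qquad\text{for all }\eps>0.
\]
\end{lemma}

\begin{proof}
Represent $x$ by tuples $X_N\in\cX_n(M_N(\bC))$. Let $S$ be an $n$-tuple of independent $N\times N$ GUE matrices normalized by $\bE\tr(S_i^2)=1/9$. For the norm $\|\cdot\|_2$, this is a Gaussian vector in a real space of dimension $nN^2$ whose coordinates have variance $1/(9N^2)$. A ball of radius $\delta$ in dimension $r$ has volume at most $(2\pi e\delta^2/r)^{r/2}$. Multiplying by the maximum of the density shows that
\begin{equation}\label{eq:smallball}
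\bP(\|S-S_0\|_2\leq\delta)\leq(9e\delta^2/n)^{nN^2/2}\leq(5\delta)^{nN^2}\qquad\text{for all }S_0\text{ and }\delta.
\end{equation}
Let $\widetilde S$ be obtained from $S$ by truncating the spectra to $[-1,1]$. This operation is $1$-Lipschitz for $\|\cdot\|_2$. As $\|S_i\|\to2/3$ in probability, $\widetilde S=S$ with probability tending to one.

Let $l,r\in\bN$, and let $q=(q_w)$ be a list of numbers in $\mathbb{Q}+i\mathbb{Q}$ indexed by the monomials $w$ of degree at most $l$ in $n+r$ variables. Define
\[
\Theta_N(S)=\inf_{Z\in\cX_r(M_N(\bC))}\max_w\left|\tr w\big((1-t)X_N+t\widetilde S,Z\big)-q_w\right|.
\]
This function is $l$-Lipschitz. So (G2) gives, for every $\gamma>0$,
\begin{equation}\label{eq:conc}
\bP(|\Theta_N-\bE\Theta_N|\geq\gamma)\leq2e^{-9N^2\gamma^2/2l^2}.
\end{equation}
There are countably many choices of $(l,r,q)$. By the Borel--Cantelli lemma we can fix samples $S_N$ such that $\Theta_N(S_N)-\bE\Theta_N\to0$ for all of them. Let $x'$ be represented by $(1-t)X_N+t\widetilde S_N$.

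Now let $z\in\cX_r(\cM)$, $l\in\bN$, and $\gamma>0$. Choose $q$ within $\gamma/4$ of the moments of $(x',z)$. Substituting representatives of $z$ for $Z$ shows that $\Theta_N(S_N)\leq\gamma/3$ for $\omega$-almost all $N$. Hence $\bE\Theta_N\leq\gamma/2$ for $\omega$-almost all $N$. By \eqref{eq:conc}, for $\omega$-almost all $N$ the event that $\Theta_N(S)<3\gamma/4$ and $\widetilde S=S$ has probability at least $\frac12$. On this event,
\[
(1-t)X_N+tS\in\Gamma(x':z;l,\gamma,N).
\]
By \eqref{eq:smallball}, at least $\frac12(t/5\eps)^{nN^2}$ balls of radius $\eps$ are needed to cover this microstate space. As this holds for infinitely many $N$, the result follows.
\end{proof}

\begin{lemma}\label{lem:perturb}
If $x,x'\in\cX_n(M)$ and $\|x-x'\|_2<\eps$, then $\bK_\eps(x:M)\geq\bK_{2\eps}(x':M)$.
\end{lemma}

\begin{proof}
Let $z$, $l\geq2$, and $\gamma$ be given. For small enough $\gamma'\leq\gamma$, every element of $\Gamma(x':(x,z);l,\gamma',N)$ is within $\eps$ of an element of $\Gamma(x:z;l,\gamma,N)$. Thus an $\eps$-cover of the second set gives a $2\eps$-cover of the first.
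\end{proof}

The last lemma is a standard consequence of the theorem of \cite{OAI-gen} that every separable II$_1$ factor is generated by two self-adjoint operators.

\begin{lemma}\label{lem:generate}
If $M$ is a separable II$_1$ factor and $n\geq2$, then the tuples generating $M$ form a dense $G_\delta$ subset of $\cX_n(M)$.
\end{lemma}

\begin{proof}
For each $z\in M$, the function $x\mapsto\inf_p\|z-p(x)\|_2$, where $p$ runs over polynomials, is upper semicontinuous. The generating tuples are the common zeros of countably many such functions, so they form a $G_\delta$ set.

For density, we may start from a tuple $x$ with $\|x_2\|<1$ and $x_1=\sum_{i=1}^r\lambda_ie_i$. Here $r\geq2$, the $\lambda_i\in(-1,1)$ are distinct, and the $e_i$ are projections of trace $1/r$ with sum $1$. For $i\geq2$, write $e_ix_2e_1=v_i|e_ix_2e_1|$ with $v_i^*v_i=e_1$ and $v_iv_i^*=e_i$. Let $g_1,g_2$ be self-adjoint generators of $e_1Me_1$. For small $\delta>0$ put
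\[
x_1'=x_1+\delta(g_1+v_2g_2v_2^*),\qquad x_2'=x_2+\delta\sum_{i\geq2}(v_i+v_i^*).
\]
These are contractions, and the $e_i$ are spectral projections of $x_1'$. The polar part of $e_ix_2'e_1=v_i(|e_ix_2e_1|+\delta e_1)$ is $v_i$. Hence $W^*(x_1',x_2')$ contains all the $e_i$ and $v_i$, and then also $g_1$ and $g_2$. So it equals $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:max}]
Let $M_0$ be a separable elementary subfactor of $\cM$. Given $M_j$, apply Lemma \ref{lem:generic} for every $n\geq2$, every $x$ in a countable dense subset of $\cX_n(M_j)$, and every $t\in\{\frac12,\frac13,\dots\}$. Let $M_{j+1}$ be a separable elementary subfactor containing $M_j$ and all the resulting tuples $x'$. Let $M$ be the closure of $\bigcup_jM_j$, which is again separable and elementary.

For each $n\geq2$, the tuples $x'$ so obtained are dense in $\cX_n(M)$. Each satisfies
\[
\bK_\eps(x':M)\geq\bK_\eps(x':\cM)\geq n\log\frac t{5\eps}\qquad\text{for all }\eps>0,
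\]
for some $t>0$. Taking $n=2$ and letting $\eps\to0$ in \eqref{eq:h} shows that $h(M)=\infty$.

For $j\geq1$, let $O_j$ be the interior of the set of $x\in\cX_n(M)$ which satisfy the inequality in \eqref{eq:deficit} for some $\eps<1/j$. Given one of the tuples $x'$, choose $\eps<1/j$ with $f(\eps)\geq n\log(10/t)$. By Lemma \ref{lem:perturb}, every $x$ with $\|x-x'\|_2<\eps$ satisfies
\[
\bK_\eps(x:M)\geq n\log\frac t{10\eps}\geq n|\log\eps|-f(\eps).
\]
So $O_j$ is open and dense. The intersection of all the $O_j$ with the set from Lemma \ref{lem:generate} is the required comeagre set.
\end{proof}

\begin{proof}[Proof of the main theorem]
Let $M$ be as in Theorem \ref{thm:max} and take $f(\eps)=|\log\eps|^{1/2}$. By the Baire category theorem and \eqref{eq:delta}, for each $n\geq2$ there is a generating $n$-tuple with $\delta_0=n$. This proves (i). The factor $M$ is separable and pseudomatricial, and every such factor satisfies (ii) by Theorem \ref{thm:indec} and (iii) by Corollary \ref{cor:inner}.
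\end{proof}

\section{Other Results}\label{sec:other}

In this section we note some further consequences and describe the limits of the method. First, one sentence suffices to separate matrix algebras from free products of diffuse algebras.

\begin{corollary}
There are a sentence $\sigma$ and $\kappa>0$ such that $\sigma\leq0$ in $M_N(\bC)$ for all large $N$, while $\sigma\geq\kappa$ in $M_1*M_2$ for all separable diffuse $M_1$ and $M_2$.
\end{corollary}

\begin{proof}
Apply Proposition \ref{prop:sentence} with $\eps=1/100$. Diffuse algebras contain unitaries of trace zero. If $\sigma<\kappa$ in $M_1*M_2$, then Theorem \ref{thm:rigid} would bound the deformation of Proposition \ref{prop:deform}(a) by $36/50$ for small $t$, contradicting the lower bound $1$.
\end{proof}

\begin{corollary}
Let $M$ be a separable pseudomatricial II$_1$ factor.
\begin{enumerate}[(i)]
\item $M$ is not a tracial crossed product $Q\rtimes G$, and in particular not a group factor $L(G)$, for any group $G$ with a non-zero homomorphism to $\bR$.
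\item If $\alpha_t:M\to M*L(\bF_\infty)$ is a pointwise $\|\cdot\|_2$-continuous path of embeddings starting at the inclusion, then $E_M\circ\alpha_t\to\mathrm{id}$ uniformly on the unit ball as $t\to0$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), a homomorphism $\phi:G\to\bR$ gives automorphisms $\theta_t(au_g)=e^{it\phi(g)}au_g$. If $\phi(g)\neq0$, these do not converge uniformly on the powers of $u_g$, contradicting Theorem \ref{thm:rigid}. For (ii), repeated use of Theorem \ref{thm:popa} with $B=\bC$ embeds $M*L(\bF_\infty)$ into $M^\omega$ over $M$, and Theorem \ref{thm:rigid} applies.
\end{proof}

\begin{remark}
By the inequality $\chi\leq\chi^*$ of Biane, Capitaine, and Guionnet \cite{BCG2003}, the non-microstate dimension satisfies $\delta_0\leq\delta^*\leq n$. Thus the generators in the main theorem also have $\delta^*=n$, and the non-microstate free entropy dimension does not detect free products either.
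\end{remark}

\begin{remark}
Two questions are not answered here. In \eqref{eq:deficit} the deficit $f$ may diverge as slowly as we like, whereas $\chi(x)>-\infty$ would require a bounded deficit. We do not know whether finite free entropy, or finite free Fisher information, forces a free product decomposition. We also do not know whether our factor is $L^2$-rigid in the sense of \cite{P2009}. Theorem \ref{thm:rigid} controls only those closable derivations whose semigroups can be dilated inside $M^\omega$.
\end{remark}

\end{document}
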